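# Sharp Decoupling Rates in Banach Spaces with the Reverse Decoupling Inequality

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine how much of the decoupling inequality for vector-valued martingales is forced by its reverse. Let $D_n(B)$ be the $L_2$ decoupling constant for martingales of length $n$ in a Banach space $B$. Our main result is the following.

**Theorem 1.** *Let $1<p\le 2\le q<\infty$. If $B$ satisfies the reverse decoupling inequality and has martingale type $p$ and martingale cotype $q$, then $D_n(B)=O(n^\alpha)$ for some $\alpha<1/2$ with $\alpha\le 1/p-1/q$. Conversely, whenever*
$$0<\alpha<\min\{1/2,\ 1/p-1/q\},$$
*there is such a space with $D_n(B)\ge cn^\alpha$ for all $n$.*

Thus, outside the Hilbertian case $p=q=2$, no assumption of power type on smoothness and convexity makes the reverse inequality imply the direct one. The spaces are explicit, and the failure occurs for homogeneous U-statistics in Bernoulli variables.

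## 1. Introduction

De la Peña and Montgomery-Smith (1995) proved that, in every Banach space, the tail of a U-statistic is controlled by the tail of its decoupled version. They proved the reverse bound for symmetric kernels. Their constants depend on the order of the statistic. To obtain constants free of the order, one decouples only the last variable and compares moments. This leads to the decoupled tangent sequences of Kwapień and Woyczyński (1992), and now the geometry of the space matters. The two inequalities hold together exactly in UMD spaces, by McConnell (1989) and unpublished work of Hitczenko.

The direct inequality alone is weaker than UMD, since it holds in $L_1$ (Cox and Veraar (2007)). The question of what the reverse inequality implies originates in Garling's (1990) study of the property UMD$^+$. It is recorded in Cox and Veraar (2007, Problem 6), in Hytönen, van Neerven, Veraar and Weis (2016, Section O), and in Yaroslavtsev (2020). For Banach function spaces UMD$^+$ implies UMD; see Kalton, Lorist and Weis (2023), who credit Hytönen. Geiss (1999) separated the corresponding constants for operators. Recently Lorist and van Neerven (2026) separated UMD constants from Hilbert transform constants, and van Neerven (2026) related the question to Stein's inequality.

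The preprint arXiv:2612.17125 (December 2026) also treats the relations among UMD, UMD$^+$ and Stein's inequality. We have seen only an excerpt of its preliminaries, and we claim no priority for the bare statement that UMD$^+$ differs from UMD. Our contribution is the sharp size of the gap in every class of smoothness and convexity.

The norms we construct use sums along segments of a tree, as in James (1974), weighted over scales in the spirit of Pisier and Xu (1987). Superreflexive spaces without UMD go back to Bourgain (1983).

## 2. Main Result

Let $\{X_i\}$ be independent random variables in a measurable space, and let $\{X_i'\}$ be an independent copy. Given functions $h_i$ with values in a Banach space $B$, put
$$d_i=h_i(X_1,\dots,X_{i-1},X_i),\qquad e_i=h_i(X_1,\dots,X_{i-1},X_i'). \tag{1}$$
We assume that $d_i$ is Bochner integrable and that $E(d_i\mid X_1,\dots,X_{i-1})=0$. Write $\|\xi\|_t=(E\|\xi\|^t)^{1/t}$. Let $D_n(B)$ be the least constant such that
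$$\Big\|\sum_{i\le n}d_i\Big\|_2\le D_n(B)\Big\|\sum_{i\le n}e_i\Big\|_2$$
for all square integrable sequences (1). The space has the *recoupling property* if
$$\Big\|\sum_{i\le n}e_i\Big\|_2\le C\Big\|\sum_{i\le n}d_i\Big\|_2 \tag{2}$$
for all such sequences, with $C$ independent of $n$.

All martingales below start at zero and have finitely many steps. The space has *martingale type* $p$, respectively *martingale cotype* $q$, if all martingale difference sequences satisfy
$$\Big\|\sum d_i\Big\|_p^p\le C\sum\|d_i\|_p^p,\qquad\text{respectively}\qquad \sum\|d_i\|_q^q\le C\Big\|\sum d_i\Big\|_q^q .$$
By Pisier (1975), these conditions say that $B$ has an equivalent $p$-uniformly smooth, respectively $q$-uniformly convex, norm. Let $\mathcal R(p,q)$ be the class of spaces with both properties and with the recoupling property.

**Theorem 1.** *Let $1<p\le2\le q<\infty$.*

*(a) (Upper bound.) For every $B\in\mathcal R(p,q)$ there are $C<\infty$ and $\alpha<1/2$, with $\alpha\le1/p-1/q$, such that $D_n(B)\le Cn^\alpha$ for all $n$.*

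*(b) (Lower bound.) For every $0<\alpha<\min\{1/2,1/p-1/q\}$ there are a separable $B\in\mathcal R(p,q)$ and $c>0$ such that $D_n(B)\ge cn^\alpha$ for all $n$.*

**Note:** By Section 3, every space with the recoupling property lies in some $\mathcal R(p,q)$. So recoupling always forces an exponent below $1/2$, and it forces no particular one. Part (b) includes 2-uniformly smooth examples and 2-uniformly convex examples. We do not decide whether the exponent $1/p-1/q$ is attained when it lies strictly between $0$ and $1/2$.

Now consider a U-statistic
$$U=\sum_{i_1<\dots<i_k\le n}f_{i_1\dots i_k}(X_{i_1},\dots,X_{i_k})$$
which is canonical, that is, each kernel has mean zero in each variable. Let $\tilde U$ be obtained by replacing $X_{i_k}$ with $X'_{i_k}$ in every term.

**Corollary 1.** *In the spaces constructed for Theorem 1(b), $\|\tilde U\|_t\le C_t\|U\|_t$ for $1<t<\infty$, with $C_t$ independent of $k$ and $n$. However, for every $k$ there is a homogeneous Bernoulli chaos $U$ of order $k$ with*
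$$P(\|U\|\ge ck^\alpha)=1,\qquad \|\tilde U\|_2\le1 .$$

**Corollary 2.** *(i) For every $p_0>1$ there is a space of Rademacher type 2 with the recoupling property and without martingale type $p_0$.*

*(ii) For every $\delta>0$ there is a space satisfying (2) with $C=1+\delta$ in which $D_n$ grows at least like a positive power of $n$.*

## 3. Preliminary Results

Let $\{\epsilon_i\}$ be independent symmetric Bernoulli variables and $\{g_i\}$ independent standard normal variables. Unless stated otherwise, they are independent of everything else. The space $B$ is UMD$^+$ if there is a constant $\Lambda$ such that
$$\Big\|\sum\epsilon_id_i\Big\|_2\le\Lambda\Big\|\sum d_i\Big\|_2 \tag{3}$$
for all martingale difference sequences. It has *cotype* $q$ if $(\sum\|v_i\|^q)^{1/q}\le C\|\sum\epsilon_iv_i\|_2$ for all vectors $v_i$. Martingale cotype $q$ implies cotype $q$.

We collect the published results that we use.

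**Proposition 1.**

*(i) (Khintchine–Kahane.) In any seminormed space, all $L_t$ norms of $\sum\epsilon_iv_i$, $1\le t<\infty$, are equivalent. The constants depend only on the exponents.*

*(ii) (Garling (1990).) If (3) holds in $L_t$ for one $t\in(1,\infty)$, then it holds for all such $t$. A UMD$^+$ space is superreflexive.*

*(iii) (Pisier (1975).) A superreflexive space has some martingale type $p>1$ and some martingale cotype $q<\infty$. Martingale type $p$ can be tested on dyadic martingales, those with differences $\epsilon_iv_i(\epsilon_1,\dots,\epsilon_{i-1})$. It implies $\|\sum d_i\|_2\le C\|(\sum\|d_i\|^p)^{1/p}\|_2$ for all martingale difference sequences.*

*(iv) (Maurey and Pisier (1976).) If $B$ has cotype $q<\infty$, then so does $L_2(B)$, and $\|\sum g_iv_i\|_2\le C\|\sum\epsilon_iv_i\|_2$.*

*(v) (Burkholder's inequality in $\ell_\sigma$, with Doob's inequality.) Let $1<\sigma,t<\infty$. Let $(N_i^R)_{i\le n}$ be finitely many scalar martingales for one filtration, with square functions $S(N^R)=(\sum_i|N_i^R-N_{i-1}^R|^2)^{1/2}$. Then the $L_t$ norms of*
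$$\Big(\sum_RS(N^R)^\sigma\Big)^{1/\sigma},\qquad\Big(\sum_R|N_n^R|^\sigma\Big)^{1/\sigma},\qquad\max_i\Big(\sum_R|N_i^R|^\sigma\Big)^{1/\sigma}$$
*are equivalent, with constants depending only on $\sigma$ and $t$.*

For (i), (v) and the last assertion of (iii), see also Hytönen, van Neerven, Veraar and Weis (2016).

We also need a standard interlacing device; see Montgomery-Smith (1998). Given (1), put
$$\Delta_{2i-1}=\tfrac12(d_i+e_i),\qquad\Delta_{2i}=\tfrac12(d_i-e_i).$$
Let $\mathcal F_{2i}=\sigma(X_m,X_m':m\le i)$, and let $\mathcal F_{2i-1}$ consist of the events in $\mathcal F_{2i}$ that are invariant under exchanging $X_i$ and $X_i'$. Then $\{\Delta_m\}$ is a martingale difference sequence, and
$$\sum\Delta_m=\sum d_i,\qquad\sum(-1)^{m+1}\Delta_m=\sum e_i. \tag{4}$$

The next lemma is due to Yaroslavtsev (2020, Proposition 8.4). We include a proof in our setting.

**Lemma 1.** *The recoupling property is equivalent to UMD$^+$. It implies (2) in every $L_t$, $1<t<\infty$.*

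**Proof:** Suppose that (3) holds in $L_t$. Apply it to $\{\Delta_m\}$, and discard either the odd or the even terms by Jensen's inequality. This gives $\|\sum\epsilon_i(d_i\pm e_i)\|_t\le2\Lambda\|\sum d_i\|_t$, and hence $\|\sum\epsilon_ie_i\|_t\le2\Lambda\|\sum d_i\|_t$. Given $\{X_i\}$, the $e_i$ are independent and centered. By symmetrization, $\|\sum e_i\|_t\le4\Lambda\|\sum d_i\|_t$.

Conversely, assume (2). By approximation, it suffices to prove (3) on finite probability spaces, where every martingale difference sequence has the law of some $\{d_i\}$ in (1). Take independent signs $\eta_i$. Let $Z_i=X_i$ if $\eta_i=1$, and $Z_i=X_i'$ otherwise. With respect to the independent variables $(X_1,X_1'),\eta_1,(X_2,X_2'),\eta_2,\dots$, the terms
$$\tfrac12\big(h_i(Z_{<i},X_i)+h_i(Z_{<i},X_i')\big),\qquad\tfrac12\eta_i\big(h_i(Z_{<i},X_i)-h_i(Z_{<i},X_i')\big)$$
form a sequence of the type (1). Its sum has the law of $\sum d_i$. In the decoupled sum, the odd terms can be integrated out, and the sum of the even terms has the law of $\frac12\sum\epsilon_i(d_i-e_i)$. Integrating out $\{X_i'\}$ in this last sum gives (3) with $\Lambda=2C$. Proposition 1(ii) completes the proof. ∎

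## 4. Proof of the Upper Bound

The Cauchy–Schwarz inequality gives $\|\sum_{i\le n} d_i\|_2\le\sqrt n\,\|\sum_{i\le n} g_id_i\|_2$ in every space. We improve this by merging consecutive differences in stages. Under (3), a fixed number of stages always gains a factor 2.

**Lemma 2.** *Let $B$ be UMD$^+$ and of cotype $q<\infty$. There are $C$ and an integer $h\ge2$ such that all martingale difference sequences of length $n$ satisfy*
$$\Big\|\sum d_i\Big\|_2\le Cn^{1/2-1/h}\Big\|\sum\epsilon_id_i\Big\|_2 .$$

**Proof:** By adding zeros we may assume that $n=2^m$. For a dyadic interval $I\subset\{1,\dots,n\}$, with halves $I^-$ and $I^+$ when $|I|\ge2$, put
$$d_I=\sum_{i\in I}d_i,\qquad g_I=|I|^{-1/2}\sum_{i\in I}g_i,\qquad g_I'=(g_{I^-}-g_{I^+})/\sqrt2 .$$
Let
$$G_j=2^{-j/2}\sum_{|I|=2^j}g_Id_I,\qquad H_j=G_{j-1}-G_j=2^{-j/2}\sum_{|I|=2^j}g_I'(d_{I^-}-d_{I^+}).$$
Given the martingale, $H_1,\dots,H_j,G_j$ are independent and symmetric. In particular, $\|G_j\|_2$ is nonincreasing in $j$.

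With the normal variables fixed, $H_j$ is the sum of the martingale differences $2^{-j/2}g_I'd_{I^-}$ and $-2^{-j/2}g_I'd_{I^+}$. Apply (3) and keep only the left halves or only the right halves. We get
$$\Big\|2^{-j/2}\sum_{|I|=2^j}\epsilon_Ig_I'd_{I^\pm}\Big\|_2\le\Lambda\|H_j\|_2 .$$
The family $(\epsilon_Ig_I')$ has the law of $(g_I)$. Adding the two bounds gives $\|G_j\|_2\le2\Lambda\|H_j\|_2$.

By conditional symmetry and the cotype of $L_2(B)$, whenever $j+h\le m$,
$$\|G_j\|_2\ge\Big\|\sum_{l=1}^hH_{j+l}\Big\|_2\ge c\Big(\sum_{l=1}^h\|H_{j+l}\|_2^q\Big)^{1/q}\ge\frac{ch^{1/q}}{2\Lambda}\|G_{j+h}\|_2 .$$
Choose $h\ge2$ so that the last factor is at least 2. Then
$$n^{-1/2}\Big\|\sum d_i\Big\|_2=\|G_m\|_2\le2^{-\lfloor m/h\rfloor}\|G_0\|_2\le2n^{-1/h}\Big\|\sum g_id_i\Big\|_2 .$$
Proposition 1(iv) replaces the normal variables by signs. ∎

Now let $B\in\mathcal R(p,q)$. Proposition 1(iii), Hölder's inequality and cotype $q$ give the inequality of Lemma 2 with exponent $1/p-1/q$. So it holds with $\alpha=\min\{1/2-1/h,\ 1/p-1/q\}$. Apply it to $\{\Delta_m\}$, and then apply (3) to $\{(-1)^{m+1}\Delta_m\}$. By (4),
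$$\Big\|\sum d_i\Big\|_2\le C(2n)^\alpha\Big\|\sum\epsilon_m\Delta_m\Big\|_2\le C\Lambda(2n)^\alpha\Big\|\sum e_i\Big\|_2 .$$
This proves Theorem 1(a).

## 5. Proof of the Lower Bound

Fix $p,q,\alpha$ as in Theorem 1(b), and choose $r$ with
$$1/q<1/r<1/p-\alpha .$$
Thus $p<r<q$. For an integer $M\ge2$ put
$$\mu=M^{1-1/r-\alpha},\qquad L=\max\{1,M^{1/2-1/r}\}.$$
The exponent $1-1/r-\alpha$ exceeds each of $0$, $1/2-1/r$ and $1-1/p$. We can therefore fix $M$ so large that
$$\mu\ge16L,\qquad\mu\ge16M^{1-1/p}. \tag{5}$$

**Note:** From now on $K$ denotes a constant depending only on $p,q,r,\alpha,M$. It may change from line to line. The scalars may be real or complex.

Let $T$ be the tree of finite strings of signs. Write $|s|$ for the length of $s$, and $a\preceq s$ if $a$ is a prefix of $s$. For a finitely supported function $v$ on $T\setminus\{\emptyset\}$ and for $a\preceq s$, put
$$v(a,s)=\sum_{a\prec b\preceq s}v(b).$$
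A *block of generation* $j\ge0$ is a set
$$Q=\{s\succeq a_Q:\ |s|\le|a_Q|+M^j\},$$
where the length of the root $a_Q$ is a multiple of $M^j$. For a family of numbers $x=(x_Q)$ indexed by the blocks, let
$$[x]=\Big(\sum_{j\ge0}\mu^{-jr}\sum_{Q\text{ of generation }j}|x_Q|^r\Big)^{1/r}.$$
We define
$$\Phi_Q(v)=\max_{s\in Q}|v(a_Q,s)|,\qquad\|v\|=[(\Phi_Q(v))_Q]. \tag{6}$$
Each unit vector $\delta_b$ has $\|\delta_b\|^r=\sum_j\mu^{-jr}<\infty$, and generation 0 shows that (6) is a norm. Let $B$ be the completion. The coordinates extend continuously to $B$, and (6) remains valid there.

The *sub-blocks* of a block $Q$ of generation $j\ge1$ are the blocks of generation $j-1$ contained in it. Blocks of generation 0 have none. Once $Q$ is fixed, we write $a=a_Q$, and $R$ ranges over its sub-blocks.

Each estimate below bounds a quantity on $Q$ by the same quantity on its sub-blocks, plus an error. The error may carry a large constant, because the weights in (6) absorb the first term.

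**Lemma 3.** *Let $x_Q,y_Q\ge0$ and $[x]<\infty$. If $x_Q\le\frac\mu2(\sum_Rx_R^r)^{1/r}+y_Q$ for every $Q$, then $[x]\le2[y]$.*

**Proof:** Every block is a sub-block of exactly one block. Hence the triangle inequality gives $[x]\le\frac12[x]+[y]$. ∎

Let $Q$ have generation $j\ge1$, and let $s\in Q$, $s\ne a$. The path from $a$ to $s$ crosses distinct sub-blocks $R_1,\dots,R_m$, where $m\le M$. Call their roots $b_1=a,b_2,\dots,b_m$, and put $b_{m+1}=s$. Then $b_{l+1}\in R_l$, and for each $1\le\ell\le m$,
$$v(a,s)=v(a,b_\ell)+v(b_\ell,b_{\ell+1})+\sum_{l>\ell}v(b_l,b_{l+1}). \tag{7}$$

For vectors $v_1,\dots,v_n\in B$, define
$$w_Q=w_Q(v_1,\dots,v_n)=\max_{s\in Q}\Big(\sum_i|v_i(a_Q,s)|^2\Big)^{1/2},\qquad W(v_1,\dots,v_n)=[w].$$
By Minkowski's inequality,
$$W(v_1,\dots,v_n)\le\Big(\sum\|v_i\|^t\Big)^{1/t}\qquad\text{for }1\le t\le\min\{2,r\}. \tag{8}$$

We first show that $W$ computes the norms of Bernoulli sums.

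**Lemma 4.** *With $W=W(v_1,\dots,v_n)$, we have*
$$K^{-1}W\le\Big\|\sum\epsilon_iv_i\Big\|_r\le KW,\qquad\Big(\sum\|v_i\|^q\Big)^{1/q}\le KW .$$
*In particular, $B$ has cotype $q$.*

**Proof:** For $Q$ of positive generation, put
$$\Psi_Q(v)=\max_R\min\{|v(a,a_R)|,\Phi_R(v)\}.$$
In (7), let $\ell$ be the last index with $\Phi_{R_\ell}(v)>\Psi_Q(v)$, or $\ell=1$ if there is none. Then the first term, and each term with $l>\ell$, is at most $\Psi_Q(v)$ in modulus. Therefore
$$\Phi_Q(v)\le\max_R\Phi_R(v)+M\Psi_Q(v). \tag{9}$$

Let $\Gamma=\sum\epsilon_iv_i$, $x_Q=\|\Phi_Q(\Gamma)\|_r$ and $z=(\sum_Rx_R^r)^{1/r}$. Thus $[x]=\|\Gamma\|_r$. Khintchine's inequality gives $w_Q\le Kx_Q$, which proves the first inequality. By the Cauchy–Schwarz inequality and Proposition 1(i),
$$E\Psi_Q(\Gamma)^{2r}\le\sum_RE\big(|\Gamma(a,a_R)|^r\Phi_R(\Gamma)^r\big)\le Kw_Q^rz^r .$$
So (9) yields
$$x_Q\le z+K\sqrt{w_Qz}\le2z+Kw_Q .$$
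In generation 0, $\Phi_Q$ is the larger modulus of two coordinates, so $x_Q\le Kw_Q$. Lemma 3 gives $\|\Gamma\|_r\le KW$.

For the last inequality, take instead $x_Q=(\sum_i\Phi_Q(v_i)^q)^{1/q}$, and define $z$ from these numbers as before. Since $q\ge2$ and $q>r$,
$$\sum_i\Psi_Q(v_i)^q\le\sum_R\min\{w_Q,x_R\}^q\le w_Q^{q-r}z^r .$$
By (9) and Young's inequality,
$$x_Q\le z+Mw_Q^{1-r/q}z^{r/q}\le2z+Kw_Q .$$
In generation 0, $x_Q\le2w_Q$. Minkowski's inequality and Lemma 3 give $(\sum\|v_i\|^q)^{1/q}\le[x]\le KW$. ∎

We turn to martingales. The difficulty is that the path attaining a maximum in $Q$ depends on the whole future. However, once a sub-block has become large, the path leading to its root is known. From then on we can treat that part of the path by the classical inequalities of Proposition 1(v). We now make this precise.

Let $(f_i)_{i\le n}$ be a martingale in $L_r(B)$ with differences $d_i$. Write
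$$\Phi_Q^*(f)=\max_i\Phi_Q(f_i),\qquad w_Q=w_Q(d_1,\dots,d_n).$$
Put
$$\beta=(r-1)/2,\qquad\sigma=r/\beta,\qquad t=r/(1+\beta).$$
Both $\sigma$ and $t$ lie in $(1,\infty)$.

Fix $Q$ of positive generation. Suppose that for each sub-block $R$ we are given an adapted nondecreasing sequence $u_{R,i}\in L_r$ with $u_{R,0}=0$. Define scalar martingales and a random variable by
$$N_i^R=\sum_{i'\le i}u_{R,i'-1}^\beta\,d_{i'}(a,a_R),\qquad z=\Big(\sum_Ru_{R,n}^r\Big)^{1/r}.$$
Note that $(\sum_Ru_{R,n}^{\beta\sigma})^{1/\sigma}=z^\beta$.

Next fix a sample point, a number $\theta>0$ and a path as in (7). Let $\ell(i)$ be the largest $l$ with $u_{R_l,i-1}>\theta$, or 1 if there is none. This is nondecreasing in $i$. Hence the sets $I_l=\{i:\ell(i)=l\}$ are disjoint intervals, and the sets $J_l=\{i:\ell(i)<l\}$ are initial intervals. By (7),
$$d_i(a,s)=\sum_{l\ge2}1_{I_l}(i)\,d_i(a,b_l)+\sum_l1_{I_l}(i)\,d_i(b_l,b_{l+1})+\sum_l1_{J_l}(i)\,d_i(b_l,b_{l+1}). \tag{10}$$
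Moreover,
$$u_{R_l,i-1}>\theta\ \text{ for } i\in I_l,\ l\ge2,\qquad u_{R_l,i-1}\le\theta\ \text{ for } i\in J_l. \tag{11}$$
These statements are pointwise, so $\theta$ and $s$ may depend on the sample point.

**Lemma 5.** *We have $\|W(d_1,\dots,d_n)\|_r\le K\|f_n\|_r$. Consequently $B$ has the recoupling property and martingale cotype $q$.*

**Proof:** Take $u_{R,i}=w_R(d_1,\dots,d_i)$, and let $V=\max_RS(N^R)$. We bound the $\ell_2$ norm in $i$ of each sum in (10).

By (11), the first sum has norm at most $MV\theta^{-\beta}$. Since the $I_l$ are disjoint, the second has norm at most $(\sum_lw_{R_l}^2)^{1/2}\le Lz$. In the third, fix $l$. The indices of $J_l$ other than the last contribute at most $\theta$, by (11). The last index contributes at most $2\Phi_Q(d_i)\le4\Phi_Q^*(f)$.

Take the maximum over $s$, and let $\theta$ decrease to $V^{1/(1+\beta)}$. We obtain
$$w_Q\le Lz+2MV^{1/(1+\beta)}+4M\Phi_Q^*(f). \tag{12}$$

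The weights $u_{R,i}$ are nondecreasing, so summation by parts gives $|N_n^R|\le2u_{R,n}^\beta\Phi_Q^*(f)$. By Proposition 1(v) and Hölder's inequality,
$$\|V\|_t\le K\|z^\beta\Phi_Q^*(f)\|_t\le K\|z\|_r^\beta\,\|\Phi_Q^*(f)\|_r .$$
Since $\|V^{1/(1+\beta)}\|_r=\|V\|_t^{1/(1+\beta)}$, Young's inequality gives
$$2M\|V^{1/(1+\beta)}\|_r\le\|z\|_r+K\|\Phi_Q^*(f)\|_r .$$
Insert this in (12) and use Doob's inequality:
$$\|w_Q\|_r\le2L\Big(\sum_R\|w_R\|_r^r\Big)^{1/r}+K\|\Phi_Q(f_n)\|_r .$$
In generation 0 the same bound follows from Proposition 1(v), applied to the two coordinates. By (8), $\|W(d_1,\dots,d_n)\|_r$ is finite. Lemma 3 and (5) now give the first assertion.

Applying Lemma 4 conditionally on the martingale, we get $\|\sum\epsilon_id_i\|_r\le K\|\sum d_i\|_r$. By Proposition 1(ii) and Lemma 1, $B$ has the recoupling property. Finally, cotype $q$ and (3) in $L_q$ give martingale cotype $q$. ∎

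**Lemma 6.** *The space $B$ has martingale type $p$.*

**Proof:** Put $\mathcal N(f)=\big\|[(\Phi_Q^*(f))_Q]\big\|_r$. Fix $n$, and let $A$ be the supremum of $\mathcal N(f)$ over dyadic martingales of length $n$ with $\sum\|d_i\|^p\le1$ everywhere. Clearly $A\le n$. We claim that $A\le K$.

For such a martingale, the integers
$$\kappa_i=\Big\lfloor M\sum_{i'\le i}\|d_{i'}\|^p\Big\rfloor$$
are predictable. Call $i$ *exceptional* if $\kappa_i>\kappa_{i-1}$. There are at most $M$ exceptional indices. Every other index with $d_i\ne0$ lies in one of the intervals
$$P_\nu=\{i:\kappa_{i-1}=\kappa_i=\nu\},\qquad0\le\nu<M.$$
Let $f^\nu$ be the dyadic martingale with differences $1_{P_\nu}(i)d_i$. Since $\sum_{i\in P_\nu}\|d_i\|^p\le1/M$, we have $\mathcal N(f^\nu)\le AM^{-1/p}$. So the variables
$$y_Q=\Big(\sum_\nu\sum_R\Phi_R^*(f^\nu)^r\Big)^{1/r}$$
satisfy
$$\big\|[y]\big\|_r=\mu^{-1}\Big(\sum_\nu\mathcal N(f^\nu)^r\Big)^{1/r}\le\mu^{-1}M^{1/r-1/p}A. \tag{13}$$

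Now take $u_{R,i}=\max_{i'\le i}\Phi_R(f_{i'})$, and let $V=\max_{R,i}|N_i^R|$. Add up (10) over an arbitrary initial interval of indices $i$.

By (11) and summation by parts, the first sum contributes at most $2MV\theta^{-\beta}$. The third contributes at most $M(\theta+2w_Q)$, where we again treat the last index separately.

In the second sum, the exceptional indices contribute at most $2Mw_Q$. At most $2M$ of the intervals $I_l\cap P_\nu$ are nonempty, and each contributes at most $2\Phi_{R_l}^*(f^\nu)$. By Hölder's inequality, their total is at most $4M^{1-1/r}y_Q$.

Choosing $\theta$ as before, we get
$$\Phi_Q^*(f)\le3MV^{1/(1+\beta)}+4Mw_Q+4M^{1-1/r}y_Q .$$
Here $S(N^R)\le u_{R,n}^\beta w_Q$, so Proposition 1(v) gives $\|V\|_t\le K\|z\|_r^\beta\|w_Q\|_r$. By Young's inequality,
$$\|\Phi_Q^*(f)\|_r\le\Big(\sum_R\|\Phi_R^*(f)\|_r^r\Big)^{1/r}+K\|w_Q\|_r+4M^{1-1/r}\|y_Q\|_r .$$
In generation 0 this follows directly from Proposition 1(v). By (8), $[w]\le1$. Lemma 3, (13) and (5) therefore give
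$$A\le K+8\mu^{-1}M^{1-1/p}A\le K+A/2,$$
and the claim follows.

We finish with the usual good-$\lambda$ argument. For any dyadic martingale, let $f^*=\max_i\|f_i\|$ and $S_i=(\sum_{i'\le i}\|d_{i'}\|^p)^{1/p}$. Fix $\lambda>0$ and $0<\delta<1$, and let $\tau$ be the first $i$ with $\|f_i\|>\lambda$. Consider the martingale with differences
$$d_i1_{\{i>\tau,\ S_i\le\delta\lambda\}}.$$
Its maximal function exceeds $\lambda$ on the event $\{f^*>3\lambda,\ S_n\le\delta\lambda\}$. The functional $\mathcal N$ dominates the $L_r$ norm of the maximal function. So the claim, applied conditionally on the past at time $\tau$, gives
$$P(f^*>3\lambda,\ S_n\le\delta\lambda)\le(K\delta)^rP(f^*>\lambda).$$
Integrate against $\lambda^{p-1}d\lambda$ and take $\delta$ small. This yields $\|f^*\|_p\le K\|S_n\|_p$, which suffices by Proposition 1(iii). ∎

We have shown that $B\in\mathcal R(p,q)$. It remains to find a martingale that is much larger than its decoupled version. We use one that follows a random branch of the tree. Let $s_i=(\epsilon_1,\dots,\epsilon_i)$, and put
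$$v_i=\delta_{(s_{i-1},+1)}-\delta_{(s_{i-1},-1)},\qquad d_i=\epsilon_iv_i,\qquad e_i=\epsilon_i'v_i. \tag{14}$$
These sequences are of the form (1).

**Lemma 7.** *For every $n$, we have $\|\sum_{i\le n}d_i\|\ge M^{-1}n^{\alpha+1/r}$ at every sample point, while $\|\sum_{i\le n}e_i\|_2\le Kn^{1/r}$.*

**Proof:** The vector $\sum d_i$ equals 1 at each of $s_1,\dots,s_n$. Choose $j$ with $M^j\le n<M^{j+1}$. The block of generation $j$ rooted at $\emptyset$ gives
$$\Big\|\sum d_i\Big\|\ge\mu^{-j}M^j=M^{j(\alpha+1/r)}\ge M^{-1}n^{\alpha+1/r}.$$

Next, $w_Q(v_1,\dots,v_n)$ vanishes unless the root of $Q$ is one of $s_0,\dots,s_{n-1}$. In any generation $j$ there are $\lceil n/M^j\rceil$ such blocks, and each has $w_Q^2\le\min\{M^j,n\}$. Considering the cases $M^j\le n$ and $M^j>n$ separately, we find
$$\lceil n/M^j\rceil\min\{M^j,n\}^{r/2}\le2nL^{jr}.$$
By (5), it follows that
$$W(v_1,\dots,v_n)^r\le2n\sum_j(L/\mu)^{jr}\le3n .$$
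Now apply Lemma 4 and Proposition 1(i), conditionally on $\{\epsilon_i\}$. ∎

Thus $D_n(B)\ge cn^\alpha$, and Theorem 1 is proved.

## 6. Proofs of the Corollaries

**Proof of Corollary 1:** Grouping the terms of $U$ by their last index writes $U$ and $\tilde U$ as the sums of two sequences (1). The first assertion therefore follows from Lemma 1.

For the second, take $2k$ independent signs, in the order $y_1,\dots,y_k,x_1,\dots,x_k$. Put $\epsilon_i=x_iy_i$ and $Y=y_1\cdots y_k$. With $v_i$ as in (14), let $U=Y\sum_{i\le k}\epsilon_iv_i$. Expand $v_i$ in products of $\epsilon_1,\dots,\epsilon_{i-1}$. For $F\subset\{1,\dots,i-1\}$,
$$Y\epsilon_i\prod_{m\in F}\epsilon_m=x_i\prod_{m\in F}x_m\prod_{m\notin F\cup\{i\}}y_m .$$
This is a product of $k$ distinct variables, of which $x_i$ is the last. So $U$ is a homogeneous chaos of order $k$, and $\tilde U=Y\sum x_i'y_iv_i$. The signs $x_i'y_i$ are independent of $\{\epsilon_i\}$. Lemma 7 gives the result after division by $Kk^{1/r}$. ∎

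**Note:** For $q=2$, the exponent $1/2$ is also the exact barrier in terms of the order. Indeed, every space of cotype 2 satisfies $\|U\|_2\le C\sqrt k\,\|\tilde U\|_2$, by the familiar random partition argument. Color the indices independently and uniformly with $k$ colors. Let $U_c$ collect the terms in which the last index, and no other, has color $c$. Averaging $\sum_cU_c$ over the colorings gives $(1-1/k)^{k-1}U$. Each $U_c$ has the law of $\tilde U_c$, which is a conditional expectation of $\sum_{i\text{ of color }c}e_i$. The Cauchy–Schwarz inequality, cotype 2 and symmetrization then give $\sum_c\|U_c\|_2\le C\sqrt k\,\|\tilde U\|_2$.

**Proof of Corollary 2:** Given $0<\alpha<1/2$, take $q=3$ and $p>1$ with $1/p>1/2+\alpha$. Then $r=2$ is admissible in Section 5. Let $B$ be the resulting space.

(i) By Lemma 4 and (8), $B$ has Rademacher type 2. The differences (14) are uniformly bounded, and their sum has norm at least $M^{-1}n^{1/2+\alpha}$. This excludes martingale type $p_0$ as soon as $1/2+\alpha>1/p_0$.

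(ii) Use complex scalars, and let $H=\ell_2(T\setminus\{\emptyset\})$. Generation 0 shows that $B\subset H$, with $\|v\|_H\le\sqrt2\|v\|$. Let $B_\vartheta=[H,B]_\vartheta$ be the complex interpolation space. By Calderón (1964), $[L_2(H),L_2(B)]_\vartheta=L_2(B_\vartheta)$ with equal norms.

Consider the linear map sending a function of $X_1,\dots,X_n$ to the decoupled sum of its martingale differences. It is a contraction for $H$-valued functions, by orthogonality. It has norm at most $K$ for $B$-valued functions. Hence $B_\vartheta$ satisfies (2) with constant $K^\vartheta$, which is at most $1+\delta$ for small $\vartheta>0$.

Let $n=M^j$ and $|s|=n$. The functional $v\mapsto v(\emptyset,s)$ has norm $n^{1/2}$ on $H$, and norm at most $\mu^j=n^{1/2-\alpha}$ on $B$. So its norm on $B_\vartheta$ is at most $n^{1/2-\vartheta\alpha}$. For the sequences (14), it follows that
$$\Big\|\sum d_i\Big\|_{B_\vartheta}\ge n^{1/2+\vartheta\alpha},\qquad\Big\|\sum e_i\Big\|_{L_2(B_\vartheta)}\le Kn^{1/2},$$
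where the second bound comes from Lemma 7. Since $D_n$ is nondecreasing, $D_n(B_\vartheta)\ge cn^{\vartheta\alpha}$ for all $n$. ∎
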